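# Multiplicity-free Hamiltonian varieties have symplectic singularities, with applications to derived Satake

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the ring of regular functions on a multiplicity-free Hamiltonian variety is finitely generated, and that its spectrum has symplectic singularities. This strengthens Ginzburg's normality theorems for derived Satake and symplectic duality, and answers his question on transfer varieties for all reductive groups. It also proves conjectures of Arakawa and of Fu–Liu. In addition, we extend Ginzburg's theorem on Ext groups of pointwise pure sheaves to targets that are neither pure nor constructible along the given cells.

## 1. Introduction

We work over $\mathbb C$. Reductive groups are connected, varieties are irreducible unless stated otherwise, and $\overline X=\operatorname{Spec}\mathbb C[X]$. A normal variety has *symplectic singularities* if its smooth locus carries a symplectic form that extends regularly to a resolution [Be].

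### Known results

Let $G$ be reductive, with Langlands dual $\check G$. Let $J_{\check G}\to\mathfrak c_{\check G}=\check{\mathfrak g}^*/\!/\check G$ be the universal centralizer. A Hamiltonian $J_{\check G}$-variety $C$ gives a Hamiltonian $\check G$-variety
$$\mathrm{Wh}_{\check G}(C)=(\check G\times C)/J_{\check G}.$$
A homomorphism $H\to G$ gives an action of $J_{\check G}$ on $J_{\check H}$. Applied to the graph $H\subset H\times G$, this defines Lafforgue's transfer variety
$$\mathrm{Wh}_{H\to G}=\mathrm{Wh}_{\check H\times\check G}(J_{\check H}).$$

Ginzburg [G25] proves a theorem on Ext groups of pointwise pure sheaves (his Theorem 1.1.1, extending [G91, BY]). He uses it to identify three families of varieties:

- $\overline{\mathrm{Wh}_{H\to G}}$ gives the kernel of functoriality for derived Satake.
- $\overline{\mathrm{Wh}_{\check G}(J_{\check H})}$ is the symplectic dual $T^*(G/H)^!$ when $H\subset G$.
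- $\overline{\mathrm{Wh}_{\check G}(\mathcal C_{\mathbf M,G})}$ is the symplectic dual $\mathbf M^!$ of an anomaly-free symplectic representation $\mathbf M$ with Coulomb branch $\mathcal C_{\mathbf M,G}$.

He shows that they are normal and of finite type (Theorems 1.3.2, 2.1.2 and 3.2.4, and Corollary 3.1.6). His Question 2.1.9 asks whether $\overline{\mathrm{Wh}_{H\to G}}$ has symplectic singularities.

The best previous results on symplectic singularities that I know of are the following.

- Da Silveira Dias and Ginzburg [DG] treat $\overline{\mathrm{Wh}_{H\to G}}$ and $(T^*\mathbf N)^!$ when the groups are products of general linear groups. The assertion for $(T^*\mathbf N)^!$ and arbitrary $G$ appears in [G25, Theorem 3.2.4(2)]. However, the last step there checks only the Cohen–Macaulay property, whereas Namikawa's criterion requires rational singularities.
- Bellamy [Bel] treats Coulomb branches of cotangent type.
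- Gannon [Ga] treats $\overline{T^*(G/U)}$, for $U$ maximal unipotent. Fu and Liu [FL] extend this to quasi-affine horospherical homogeneous spaces.
- Gannon and Webster [GW] treat $\overline{T^*(G/U_P)}$ for $G=GL_n$ or $SL_n$, where $U_P$ is the unipotent radical of a parabolic subgroup.

### New results

Let $X$ be a normal Poisson variety with a Hamiltonian action of a reductive group $G$. Let $\mu:X\to\mathfrak g^*$ be the equivariant moment map, and let $M$ be the closure of $\mu(X)$. Call $X$ **multiplicity-free** if it is smooth and symplectic over a dense open subset of $M$, and its general $G$-orbits are coisotropic.

**Theorem 1.** *If $X$ is multiplicity-free, then $\mathbb C[X]$ is finitely generated, the map $X\to\overline X$ is birational, and both $X$ and $\overline X$ have symplectic singularities.*

We do not assume that $X$ is quasi-affine or conical, or that its Poisson structure is nondegenerate on the whole smooth locus.

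**Theorem 2.** *Let $H\subset G$ be reductive groups and let $\mathbf M$ be an anomaly-free symplectic representation of $H$. Then $\overline{\mathrm{Wh}_{\check G}(\mathcal C_{\mathbf M,H})}$ is of finite type and has symplectic singularities. The same holds for:*

1. *$\overline{\mathrm{Wh}_{H\to G}}$ and $\overline{\mathrm{Wh}_{\check G}(J_{\check H})}$, for every homomorphism $H\to G$ of reductive groups;*
2. *$T^*(G/H)^!$, for every reductive subgroup $H\subset G$;*
3. *$\mathbf M^!$ and $\mathcal C_{\mathbf M,G}$, for every anomaly-free symplectic representation $\mathbf M$ of $G$, whether or not of cotangent type.*

**Corollary 3.**

1. *The genus zero Moore–Tachikawa varieties have symplectic singularities in every Lie type. The genus zero chiral algebras of class $\mathcal S$ are quasi-lisse, as conjectured in [Ar].*
2. *For every smooth spherical variety $Y$, the ring $\mathbb C[T^*Y]$ is finitely generated and $\overline{T^*Y}$ has symplectic singularities.*
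3. *$\overline{T^*(G/U_P)}$ has symplectic singularities for all $G$ and $P$. Hence Conjecture 1.7 of [FL] holds.*

Section 6 states and proves the extension of [G25, Theorem 1.1.1].

The proof of Theorem 1 studies the volume form rather than the symplectic form. On a generically finite cover, the volume form is the product of a regular form from the moment image and a logarithmic form along torus fibres. This excludes poles, and [BCHM] then gives finite generation.

The generic description of moment maps used below goes back to Guillemin–Sternberg and Knop [Kn]. Lemma 3.2 is a family version of the argument of Hinich and Panyushev for nilpotent orbits [Pa]. Fu and Liu [FL] earlier applied the minimal model program to affine closures of cotangent bundles.

## 2. A criterion for finite generation

We use three standard results.

- **[BCHM, Theorem 1.2].** Let $(Y,\Delta)$ be a klt pair with rational boundary, projective and birational over an affine variety. Then $\bigoplus_{k\ge0}H^0(Y,\lfloor k(K_Y+\Delta)\rfloor)$ is finitely generated.
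- **[KM, Theorem 5.22].** Canonical singularities are rational. They are therefore Gorenstein when the canonical divisor is Cartier.
- **[Na, Theorem 6].** A normal variety has symplectic singularities if and only if it has rational Gorenstein singularities and a symplectic form on its smooth locus.

For a rational top form $\Omega$ and a divisorial valuation $v$, write $\operatorname{ord}_v\Omega$ for the order of $\Omega$ along the corresponding divisor on a smooth model.

**Proposition 2.1.** *Let $X$ be a normal variety and let $\Omega$ be a rational top form with $\operatorname{div}_X\Omega=0$. Suppose that $R=\mathbb C[X]$ contains a finitely generated subalgebra $R'$ with fraction field $\mathbb C(X)$ such that*
$$\operatorname{ord}_v\Omega\ge0\quad\text{for every divisorial valuation }v\text{ that is nonnegative on }R'.\tag{1}$$
*Then $R$ is finitely generated, and every prime divisor of $\overline X$ is the birational transform of one on $X$. Both $X$ and $\overline X$ have rational Gorenstein singularities.*

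*Proof.* After normalizing $R'$, we may assume that $X'=\operatorname{Spec}R'$ is normal. By Chow's lemma, $X$ contains a smooth quasi-projective open set $X_1$ whose complement has codimension at least two. Thus $R=\mathbb C[X_1]$.

Compactify $X_1$ over $X'$ and resolve. This gives a smooth variety $Y\supset X_1$, projective and birational over $X'$, such that $D=Y\setminus X_1$ is a simple normal crossings divisor.

By (1), $\operatorname{div}_Y\Omega$ is effective, and it is supported on $D$. Hence
$$B=2\operatorname{div}_Y\Omega+D\ \sim\ 2\left(K_Y+\tfrac12D\right)$$
is effective with support exactly $D$. The pair $(Y,\frac12D)$ is klt, so $\bigoplus_kH^0(Y,kB)$ is finitely generated. This algebra surjects onto
$$\bigcup_kH^0(Y,kB)=\mathbb C[Y\setminus D]=R.$$
Thus $R$ is finitely generated.

The ring $R$ is the intersection of the local rings of the prime divisors of $X$. Any defining family of discrete valuation rings of a Krull domain contains all its localizations at height one primes [Ma, Theorem 12.3]. This proves the assertion on divisors, and gives $\operatorname{div}_{\overline X}\Omega=0$.

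Finally, a divisorial valuation with centre on $X$ or on $\overline X$ is nonnegative on $R'$. Its discrepancy is $\operatorname{ord}_v\Omega\ge0$. Both varieties therefore have canonical singularities and trivial canonical divisor. ∎

## 3. The volume form of a multiplicity-free variety

Let $X$ be multiplicity-free. Identify $\mathfrak g^*$ with $\mathfrak g$ using a nondegenerate invariant symmetric form $(\ ,\ )$. Let $\omega$ be the rational 2-form inverse to the Poisson bivector.

By generic smoothness and equivariance, there is a smooth, dense, $G$-stable open set $M^\circ\subset M$ over which $X$ is smooth and symplectic and $\mu$ is smooth and surjective. For $p\in\mu^{-1}(M^\circ)$ we have the usual identities
$$\ker d_p\mu=(\mathfrak gp)^\omega,\qquad T_{\mu(p)}M=\mathfrak g_p^\perp,\qquad \omega(ap,bp)=\pm(\mu(p),[a,b]).\tag{2}$$
Here $\mathfrak g_p$ is the stabilizer, and the sign depends only on conventions.

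Let $2m$ be the dimension of a general orbit in $M$, and put $r=\dim M-2m$. By (2), $\dim\mathfrak gp=\dim M$, and $\dim(\mathfrak gp\cap\ker d_p\mu)=r$ for general $p$. Since $\dim\ker d_p\mu=\dim X-\dim M$, coisotropy of general orbits is equivalent to
$$\dim X=2m+2r.\tag{3}$$
Put $\Omega=\omega^{m+r}$.

### 3.1. The general fibres

Up to conjugacy, there are finitely many pairs $(L,e)$ consisting of a Levi subgroup and a nilpotent element $e\in\mathfrak l$. Let $\mathfrak z$ denote the centre of $\mathfrak l$. By Jordan decomposition, for one such pair there is an irreducible locally closed set
$$S^\circ\subset\{s\in\mathfrak z:\mathfrak g_s=\mathfrak l\}$$
such that $G\cdot(S^\circ+e)$ is dense in $M$. Shrink $S^\circ$ so that it is smooth and $(g,s)\mapsto g(s+e)$ is a smooth map to $M^\circ$.

Take $\xi=s+e$ with $s\in S^\circ$, and $p\in\mu^{-1}(\xi)$. Then $T_\xi M=[\mathfrak g,\xi]+T_sS^\circ$. The space $[\mathfrak g,\xi]$ is orthogonal to $\mathfrak z$, and the form is nondegenerate on $\mathfrak z$. So the sum is direct and $\dim S^\circ=r$. By (2),
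$$\mathfrak z\cap\mathfrak g_p=\mathfrak z\cap(T_sS^\circ)^\perp.\tag{4}$$

The left side of (4) is the Lie algebra of a subtorus of $Z(L)^\circ$, and there are only countably many subtori. Hence the Gauss map $s\mapsto T_sS^\circ$ is constant. So $S^\circ$ is open in an affine subspace $S\subset\mathfrak z$, and (4) is a fixed subspace $\mathfrak z_0$.

Choose a subtorus $A\subset Z(L)^\circ$ with $\mathfrak z=\mathfrak a\oplus\mathfrak z_0$, and a basis $\eta_1,\dots,\eta_r$ of its cocharacter lattice. The functions $x_i=(\,\cdot\,,\eta_i)$ are affine coordinates on $S$. The torus $A$ acts on $\mu^{-1}(S^\circ+e)$ with finite stabilizers.

The stabilizer in $G$ of $s+e$ is $L_e$, the centralizer of $e$ in $L$. Hence
$$N^\circ=G/L_e\times S^\circ\longrightarrow M^\circ$$
is étale. Put
$$\widehat X=X\times_MN^\circ=G\times^{L_e}\mu^{-1}(S^\circ+e),$$
and let $f:\widehat X\to N^\circ$ be the projection. The scheme $\widehat X$ is étale over $\mu^{-1}(M^\circ)$, so it is symplectic. Since $A$ is central in $L$, it acts on $\widehat X$ by $a[g,p]=[g,ap]$. This action commutes with $G$, has finite stabilizers, and preserves the fibres of $f$.

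**Lemma 3.1.** *The generic fibre of $\mu:X\to M$ is affine.*

*Proof.* Its geometric generic fibre is that of $f$. By (3), this is smooth of dimension $r$. The $r$-dimensional torus $A$ acts on it with finite stabilizers, so every orbit is open. It is therefore a finite disjoint union of tori. Affineness descends along field extensions. ∎

### 3.2. A regular form on the base

Complete $e$ to an $\mathfrak{sl}_2$-triple in $\mathfrak l$, and let $\mathfrak l=\bigoplus\mathfrak l_j$ be the resulting grading. If $e=0$, use the trivial grading. Choose a parabolic subalgebra $\mathfrak l\oplus\mathfrak u$ of $\mathfrak g$, and put
$$\mathfrak q=\mathfrak l_{\ge0}\oplus\mathfrak u,\qquad V=\mathfrak l_{\ge2}\oplus\mathfrak u.$$
Then $\mathfrak q\perp V$. The parabolic subgroup $Q$ with Lie algebra $\mathfrak q$ contains $L_e$ and preserves $s+V$ for each $s\in\mathfrak z$. Define
$$N=G\times^Q(S+V).$$
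This variety is smooth over $S$ and proper over $\mathfrak g$.

For $s\in S^\circ$ we have $[\mathfrak q,s+e]=V$. Indeed, $[\mathfrak l_{\ge0},e]=\mathfrak l_{\ge2}$, and $\operatorname{ad}(s+e)$ is invertible on $\mathfrak u$. Therefore the injective map
$$N^\circ\to N,\qquad (gL_e,s)\mapsto[g,s+e],$$
is dominant, and hence is an open embedding. In particular, $N\to M$ is proper, surjective and generically finite.

The fibres of $N^\circ\to S^\circ$ are adjoint orbits. Their Kirillov–Kostant forms define a relative 2-form $\sigma$.

**Lemma 3.2.** *The form $\sigma$ extends to a regular section of $\Omega^2_{N/S}$. Consequently*
$$\Theta=dx_1\wedge\dots\wedge dx_r\wedge\sigma^m$$
*is a regular top form on $N$.*

*Proof.* We may check regularity after pulling back along the smooth surjection $G\times(S+V)\to N$. The pullback is left invariant, so we compute it at $(1,\xi)$ with $\xi\in Q(S^\circ+e)$.

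Let $(a,v)$ and $(b,w)$ in $\mathfrak g\oplus V$ be relative tangent vectors. Write $v=[c,\xi]$ and $w=[c',\xi]$ with $c,c'\in\mathfrak q$. The value of the form is
$$(\xi,[a+c,b+c'])=(\xi,[a,b])+(a,w)-(b,v),$$
because $(\xi,[c,c'])=(c,w)=0$. The right side is regular for all $\xi\in S+V$. ∎

### 3.3. Factorization of the volume form

Replace $\widehat X$ by a connected component. It still dominates both $X$ and $N$. Write $\eta_i$ also for the vector fields of the $A$-action.

The weights of rational $A$-semi-invariants on $\widehat X$ form a sublattice of finite index in the character lattice. To see this, take an $A$-stable affine open set, which exists by Sumihiro's theorem, and use that the action has finite kernel. We may therefore choose $k>0$ and $a_1,\dots,a_r\in\mathbb C(\widehat X)^\times$ with
$$\eta_i(a_j)=k\,\delta_{ij}\,a_j.$$

**Lemma 3.3.** *For some $c\in\mathbb C^\times$, the pullback of $\Omega$ to $\widehat X$ equals*
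$$c\,f^*\Theta\wedge\frac{da_1}{a_1}\wedge\dots\wedge\frac{da_r}{a_r}.\tag{5}$$

*Proof.* Write $dx=dx_1\wedge\dots\wedge dx_r$.

We first show that $\iota_{\eta_i}\omega=\pm dx_i$. By $G$-invariance it suffices to check this at a point $[1,p]$, with $\mu(p)=\xi=s+e$. At that point the moment map equation gives $\iota_{\eta_i}\omega=\pm d(\mu,\eta_i)$. This equals $\pm dx_i$, because $\eta_i\perp[\mathfrak g,\xi]$.

Next, the level sets of $(x_1,\dots,x_r)$ on $\widehat X$ are smooth of dimension $2m+r=\dim M$. By (2), the $G$-orbits are open in them. The last identity in (2) then shows that $\omega$ and $\pm f^*\sigma$ agree on each level set. Hence
$$dx\wedge\omega^m=\pm f^*\Theta.$$

Since $\eta_i(x_j)=0$, it follows that
$$\iota_{\eta_1}\cdots\iota_{\eta_r}\,\omega^{m+r}
=\pm\frac{(m+r)!}{m!}\,dx\wedge\omega^m
=\pm\frac{(m+r)!}{m!}\,f^*\Theta.$$
The $\eta_i$ are tangent to the fibres of $f$. So the same contraction sends $f^*\Theta\wedge\bigwedge_j da_j/a_j$ to $\pm k^rf^*\Theta$. Contraction with linearly independent vectors is injective on top forms, which proves (5). ∎

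## 4. Proof of Theorem 1

**Step 1.** *If a divisorial valuation $v$ of $\mathbb C(X)$ is nonnegative on $\mathbb C[M]$ and nontrivial on $\mathbb C(M)$, then $\operatorname{ord}_v\Omega\ge0$.*

Extend $v$ to a divisorial valuation $\hat v$ of the finite extension $\mathbb C(\widehat X)$. Since $N\to M$ is proper, $\hat v$ has a centre on $N$. This centre is not the generic point.

Realize $\hat v$ by a prime divisor $E$ on a smooth model $W$. After shrinking $W$ around the generic point of $E$, we may assume that:

- $f:W\to N$ is a morphism;
- $E=\{t=0\}$ is smooth;
- each $a_j$ is a power of $t$ times a unit.

Since $f(E)$ is not dense in $N$, the pullback of the top form $\Theta$ to $E$ vanishes. Thus there are regular forms $\alpha,\beta,\gamma,\delta$ with
$$f^*\Theta=t\alpha+dt\wedge\beta,\qquad
\bigwedge_j\frac{da_j}{a_j}=\gamma+\frac{dt}{t}\wedge\delta.$$
The wedge product of these two expressions is regular. By Lemma 3.3, $\operatorname{ord}_{\hat v}\Omega\ge0$.

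If $n$ is the ramification index, the Hurwitz formula gives
$$\operatorname{ord}_{\hat v}\Omega+1=n(\operatorname{ord}_v\Omega+1).$$
So the integer $\operatorname{ord}_v\Omega+1$ is positive, as required.

**Step 2.** *The form $\omega$ is symplectic on the whole smooth locus of $X$.*

Let $D\subset X$ be a prime divisor. If $D$ dominates $M$, it meets the symplectic locus, so $\operatorname{ord}_D\Omega=0$. Otherwise Step 1 gives $\operatorname{ord}_D\Omega\ge0$.

On the other hand, $\Omega^{-1}$ is a constant multiple of the top exterior power of the regular Poisson bivector. Thus $\operatorname{ord}_D\Omega\le0$. Hence $\operatorname{div}_X\Omega=0$, and the bivector is nondegenerate on the smooth locus.

**Step 3.** *Conclusion.*

Let $X_\eta$ be the generic fibre of $\mu$ and put $R=\mathbb C[X]$. By Lemma 3.1 and flat base change,
$$X_\eta=\operatorname{Spec}\big(R\otimes_{\mathbb C[M]}\mathbb C(M)\big).$$
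Choose a finitely generated algebra $R'$ with $\mathbb C[M]\subset R'\subset R$ that generates this ring over $\mathbb C(M)$. Its fraction field is $\mathbb C(X)$.

Let $v$ be a divisorial valuation that is nonnegative on $R'$. If $v$ is nontrivial on $\mathbb C(M)$, Step 1 gives $\operatorname{ord}_v\Omega\ge0$. If $v$ is trivial on $\mathbb C(M)$, it is nonnegative on the coordinate ring of $X_\eta$. It then has a centre in the smooth symplectic variety $\mu^{-1}(M^\circ)$, so again $\operatorname{ord}_v\Omega\ge0$.

Proposition 2.1 now applies. Thus $R$ is finitely generated, $X\to\overline X$ is birational, and both varieties have rational Gorenstein singularities.

Every prime divisor of $\overline X$ comes from $X$. So $\omega$ is regular and nondegenerate in codimension one on $\overline X$, and hence on its whole smooth locus. Namikawa's criterion completes the proof. ∎

## 5. Applications

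**Lemma 5.1.** *Let $X$ have symplectic singularities and a Hamiltonian action of a reductive group $K$. Let $\mathcal S\subset\mathfrak k^*$ be a Slodowy slice, and put $X_{\mathcal S}=\mu^{-1}(\mathcal S)$. Then $K\times X_{\mathcal S}\to X$ is smooth, and every connected component of $X_{\mathcal S}$ has symplectic singularities.*

*Proof.* The map is a base change of the smooth map $K\times\mathcal S\to\mathfrak k^*$. Hence $X_{\mathcal S}$ is normal with rational Gorenstein singularities, and its smooth locus is $X_{\mathcal S}\cap X_{\rm reg}$.

The slice meets coadjoint orbits transversally in symplectic subvarieties [GG, §3]. Its preimage in $X_{\rm reg}$ is therefore a symplectic subvariety. Apply Namikawa's criterion. ∎

The next proposition strengthens the normality conclusion of [G25, Theorem 1.3.2] when $C$ is an integrable system.

**Proposition 5.2.** *Let $C$ be a normal affine Poisson variety with a Hamiltonian $J_{\check G}$-action. Let $B\subset\mathfrak c_{\check G}$ be the closure of its moment image. Suppose that $\dim C=2\dim B$, and that $C$ is smooth and symplectic over a dense open subset of $B$. Then $\overline{\mathrm{Wh}_{\check G}(C)}$ is of finite type, and both it and $C$ have symplectic singularities.*

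*Proof.* Put $X=\mathrm{Wh}_{\check G}(C)$ and $2m=\dim\check G-\operatorname{rk}\check G$. We use the following properties of the construction [G25, §§1.2 and 6.2]:

- $X$ is a quasi-affine Hamiltonian $\check G$-scheme over the regular locus $\check{\mathfrak g}^*_{r}$.
- The map $\check G\times C\to X$ is smooth and surjective, of relative dimension $\operatorname{rk}\check G$.
- The construction takes smooth symplectic varieties to smooth symplectic varieties.
- Restriction to the Kostant slice recovers $C$.

Thus $X$ is irreducible and normal, of dimension $2m+2\dim B$. Its moment image is dense in the preimage of $B$ in $\check{\mathfrak g}^*_r$. That preimage has dimension $2m+\dim B$ and consists of orbits of dimension $2m$. Moreover, $X$ is smooth and symplectic over a dense open subset of it.

By (3), $X$ is multiplicity-free. Theorem 1 gives the assertion for $\overline X$. Lemma 5.1, applied to $X$ and the Kostant slice, gives the assertion for $C$. ∎

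### Proof of Theorem 2

The Coulomb branch $C=\mathcal C_{\mathbf M,H}$ is a normal affine Poisson variety of dimension $2\operatorname{rk}H$. It carries a Hamiltonian $J_{\check H}$-action, and is a torsor over a dense open subset of $\mathfrak c_{\check H}$. See [BFN1, BDFRT], as recalled in [G25, §6.4].

Over that open set, $C$ is smooth. It is also symplectic there, because the commuting coordinates of $\mathfrak c_{\check H}$ have Hamiltonian vector fields that frame the fibres.

For $H\subset G$, the map $\mathfrak c_{\check H}=\mathfrak h/\!/H\to\mathfrak g/\!/G=\mathfrak c_{\check G}$ is finite. Therefore Proposition 5.2 applies to $C$ with its induced $J_{\check G}$-action. This proves the first assertion.

Taking $H=G$ gives (3). For $\mathbf M=0$ we have $C=J_{\check H}$, which gives (2). Taking $\mathbf M=0$ and the graph $H\subset H\times G$ gives the assertion for $\overline{\mathrm{Wh}_{H\to G}}$.

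It remains to treat $\overline{\mathrm{Wh}_{\check G}(J_{\check H})}$ for an arbitrary homomorphism. Put $X=\mathrm{Wh}_{H\to G}$, and let $\mathcal S$ be the Kostant slice of $\check H$. Then $X_{\mathcal S}=\mathrm{Wh}_{\check G}(J_{\check H})$.

The quasi-affine variety $X$ is open in $\overline X$, with complement of codimension at least two. By the smoothness assertion of Lemma 5.1, the same holds for $X_{\mathcal S}$ in the normal affine scheme $(\overline X)_{\mathcal S}$. Hence $\overline{X_{\mathcal S}}=(\overline X)_{\mathcal S}$, which has symplectic singularities by that lemma. ∎

### Proof of Corollary 3

1. The Moore–Tachikawa variety of $\check G$ with $b\ge1$ punctures is $\overline{\mathrm{Wh}_{G\to G^{b-1}}}$ for the diagonal map ([BFN2, §5], [G25, §2]). It has symplectic singularities by Theorem 2. It therefore has finitely many symplectic leaves [Ka, Theorem 2.3]. Arakawa [Ar] identifies it with the associated variety of the corresponding chiral algebra. Finiteness of the leaves of the associated variety is the definition of quasi-lisse.

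2. A smooth $G$-variety $Y$ is spherical exactly when general orbits in $T^*Y$ are coisotropic ([Kn], [Ti, Theorem 25.4]). Apply Theorem 1 to $T^*Y$.

3. Let $L$ be a Levi factor of $P$. By the Bruhat decomposition, $G/U_P$ is spherical under $G\times L$, so part 2 applies. By [FL, Theorem 1.6(2)], the conclusion is equivalent to their Conjecture 1.7. That conjecture says that, for semisimple $G$, the bundle of lines in $G\times^B\mathfrak u_P^\perp$ is of Fano type, where $B\subset P$ is a Borel subgroup. ∎

## 6. The Ext theorem without purity of the target

This section is independent of the preceding ones, including in its notation.

Let $X$ be a projective variety, possibly reducible, with an action of a torus $T$. Suppose that it is partitioned into $T$-stable cells $j_i:X_i\hookrightarrow X$, for $1\le i\le n$, with each union $X_{\le i}$ closed. Suppose that each $X_i$ is equivariantly isomorphic to a linear representation, with origin $x_i$.

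Let $\Bbbk$ be a field or a principal ideal domain. Put
$$\mathbb H=H_T^\bullet(-,\Bbbk),\qquad S=\mathbb H(\mathrm{pt}),\qquad Q=\operatorname{Frac}S,\qquad A=\mathbb H(X).$$
Assume that the nonzero weights of the cells remain nonzero in $S$. This always holds for $\Bbbk=\mathbb Z$ or $\mathbb C$.

Fix a set $\Sigma$ of indices $i$ for which $X_i^T=\{x_i\}$. Call $F\in D^b_T(X,\Bbbk)$ **admissible** if $N_i=\mathbb H(j_i^!F)$ is $S$-torsion-free for $i\in\Sigma$ and is zero for $i\notin\Sigma$.

Let $E\in D^b_T(X,\Bbbk)$ be such that each $j_i^*E$ is a finite direct sum of shifts of the constant sheaf $\Bbbk$. Call $E$ **full at $i$** if $\mathbb H(E)\to\mathbb H(j_i^*E)$ is onto.

**Theorem 4.** *Suppose that $E$ is full at every $i\in\Sigma$. The map*
$$h_F:\operatorname{Ext}^\bullet_{D_T(X)}(E,F)\longrightarrow\operatorname{Hom}^\bullet_A(\mathbb H(E),\mathbb H(F))$$
*is bijective for every admissible $F$, provided that either of the following holds:*

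*(a) It is bijective for the skyscraper sheaves at the points $x_i$, $i\in\Sigma$.*

*(b) $E$ is full at every cell meeting a connected component of $X^T$ that contains some $x_i$ with $i\in\Sigma$. This is automatic if $X^T$ is finite.*

Under the hypotheses S1–S3 of [G25, Theorem 1.1.1], a pure $E$ is full on $\Sigma$ [G25, §4.1]. Condition (a) is the one-point case of that theorem, and every target allowed there is admissible. For affine Grassmannians, S3 holds at every cell, so (b) applies directly.

Thus Theorem 4 removes the auxiliary linear subvariety, the purity of $F$, and the constructibility of $F$ along the cells. It also allows integral and modular coefficients.

For example, take $\Bbbk=\mathbb C$, let $X$ be a flag variety, and let $E$ be the IC sheaf of a Schubert variety. Then $F$ may be the IC sheaf of *any* $T$-stable closed subvariety. Its hyperbolic localizations are pure [Br], so the modules $N_i$ are free.

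*Proof.* Let $I_i$ be the kernel of $A\to\mathbb H(X_i)=S$, and put $E_i=\mathbb H(j_i^*E)$. The module $E_i$ is free. For $i\in\Sigma$, fullness therefore gives a splitting
$$\mathbb H(E)/I_i\mathbb H(E)\cong E_i\oplus K_i.$$

**One cell.** Suppose that $F=j_{i*}F'$, and put $N=\mathbb H(F')$. By adjunction, the source of $h_F$ is $\operatorname{Hom}_S(E_i,N)$. Its target is $\operatorname{Hom}_S(\mathbb H(E)/I_i\mathbb H(E),N)$.

Both vanish if $N=0$. If $i\in\Sigma$, then $h_F$ is injective with cokernel $\operatorname{Hom}_S(K_i,N)$. It is therefore bijective for torsion-free $N$ once we know that $K_i$ is torsion.

**The module $K_i$ is torsion.** Under (a), we have $\operatorname{Hom}_S(K_i,S)=0$. Since $K_i$ is finitely generated, it is torsion.

For (b), note first that each connected component $Z$ of $X^T$ is projective and is paved by the affine spaces $Z_k=X_k^T$ that it contains. Since $H^0(Z)$ has rank one, exactly one of these cells is a point. It is the first cell, because the first cell is closed.

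Let $Z$ be the component containing $x_i$. We claim that
$$\ker\big(\mathbb H(Z,E)\to E_i\big)=H^{>0}(Z)\cdot\mathbb H(Z,E).\tag{6}$$
The right side is clearly contained in the left.

Suppose that $u\in\mathbb H(Z,E)$ vanishes on $Z_{<k}$, where $Z_k$ has positive dimension. Its restriction to $Z_{\le k}$ comes from
$$\mathbb H_c(Z_k,E)=\tau\cdot\mathbb H(Z_k,E),$$
where $\tau$ generates $H_c^{2\dim Z_k}(Z_k)$. Since $Z$ is paved, the image of $\tau$ in $H^\bullet(Z_{\le k})$ extends to a class $\tilde\tau\in H^{>0}(Z)$.

By fullness at $k$, there is $u'\in\mathbb H(Z,E)$ such that $u-\tilde\tau u'$ vanishes on $Z_{\le k}$. Repeating this for successive cells proves (6).

By the localization theorem, $Q\otimes_S\big(\mathbb H(E)/I_i\mathbb H(E)\big)$ is the quotient of $Q\otimes_S\mathbb H(Z,E)$ by the action of $H^{>0}(Z)$. Thus (6) gives $Q\otimes_SK_i=0$.

**Induction on cells.** An admissible $F$ is a successive extension of the objects $j_{i*}j_i^!F$, whose cohomology modules are the $N_i$.

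Let $i,k\in\Sigma$ be distinct. Each component of $X^T$ has only one zero-dimensional cell, so $x_i$ and $x_k$ lie in different components. By localization, some element of $A$ vanishes at $x_i$ but not at $x_k$. Since $N_k$ is torsion-free, $\operatorname{Hom}_A(N_i,N_k)=0$. By induction, all connecting maps in cohomology for these extensions vanish.

It remains to consider a triangle $F'\to F\to F''$ whose cohomology sequence is short exact, with $h_{F'}$ and $h_{F''}$ bijective. Left exactness of $\operatorname{Hom}_A(\mathbb H(E),-)$ shows that $\operatorname{Ext}^\bullet(E,F')\to\operatorname{Ext}^\bullet(E,F)$ is injective. The sequence of Ext groups is therefore short exact. A diagram chase with the left exact sequence of Hom groups shows that $h_F$ is bijective. ∎
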